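\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ass}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}

\title[Localization on graphs of bounded degree]{Almost sure localization of vertex-reinforced random walk on graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Volkov conjectured in 2001 that vertex-reinforced random walk has almost surely finite range on every graph of bounded degree, and he proved this for trees. We prove it for every triangle-free graph of bounded degree. For the lazy walk, we prove it for every graph of bounded degree. Nothing is assumed about volume growth, symmetry or parity. The proof uses the resolvent of the walk in its frozen environment, a time-reversal inequality, and a rearrangement of the history of the walk by level.
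\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Vertex-reinforced random walk (VRRW), introduced by Pemantle \cite{P}, moves to a neighbor with probability proportional to one plus the number of earlier visits there. The basic question is whether this memory confines the walk to a finite set. Pemantle and Volkov \cite{PV} showed that on $\mathbb Z$ it does. Volkov \cite{V} showed that it does with positive probability on every graph of bounded degree, and with probability one on trees of bounded degree. He conjectured that the probability is one on every graph of bounded degree.

A trap that works with positive probability does not settle the question. It has to be built in fresh territory, and heavily visited vertices nearby may pull the walk away first. Moreover, the Markov chain obtained by freezing the visit counts has no useful spectral gap. We deal with both difficulties and obtain the following two results.
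\begin{enumerate}
\item Volkov's conjecture holds for all triangle-free graphs.
\item For the lazy walk, whose current vertex counts as one of its neighbors, the conjecture holds for all graphs of bounded degree.
\end{enumerate}

\subsection{The model and the main theorem}

\begin{construction}
Let $G$ be a connected graph with at least one edge and with root $o$. Loops are allowed, and $x\sim x$ means that $x$ has a loop. Each vertex has at most $D$ neighbors, where $D\geq2$. The walk starts at $o$, and every vertex starts with weight $1$. From $x$, the walk steps to $y\sim x$ with probability proportional to the current weight of $y$. The weight of $y$ then increases by $1$.
\end{construction}

\begin{ass}\label{ass}
Either \textup{(a)} $G$ has no loops and no triangles, or \textup{(b)} every vertex of $G$ has a loop.
\end{ass}

\begin{theorem}\label{main}
Under Assumption \ref{ass}, VRRW almost surely visits only finitely many vertices.
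\end{theorem}

Some comments on the statement follow.
\begin{itemize}
\item The graph may have exponential growth and odd cycles. Case (a) includes products of trees and tilings of the hyperbolic plane by pentagons. Case (b) is the lazy walk on an arbitrary graph of bounded degree.
\item In \cite{V}, the visit at time $0$ is counted. That walk is ours, started at a neighbor of $o$ and conditioned on its first step. The theorem therefore covers it.
\item We also show that, in a natural continuous time, the empirical occupation measure converges almost surely to a finitely supported limit (Theorems \ref{step1} and \ref{step2}).
\end{itemize}

\subsection{Background and previous work}

\subsubsection{Localization}
On $\mathbb Z$, Tarr\`es \cite{T1,T2} proved that the walk ends up on five vertices. Limic and Volkov \cite{LV} treat complete-like graphs. Bena\"im and Tarr\`es \cite{BT} allow loops and symmetric edge weights, and they prove localization with positive probability near strictly stable equilibria. For superlinear reinforcement, see \cite{BRS,CT}. For linear reinforcement on general infinite graphs, the closest almost sure result we know in the literature is Volkov's theorem for trees.

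\subsubsection{Frozen resolvents}
Dembo and Yang \cite{DY} study a fast particle that deposits mass where it stands, and whose generator depends on the deposit. They freeze the deposit and regularize the Poisson equation by a spectral parameter. They differentiate the resolvent along the slow evolution, and then extract a martingale by Dynkin's formula. Section \ref{sec:two} applies this idea to VRRW. Their bounds use a spectral gap. We use instead the matrix-forest formula, which shows that the logarithm of each resolvent entry moves at bounded speed. Poisson equations for VRRW on finite graphs go back to Bena\"im \cite{B}; see also \cite{PR}.

\subsubsection{Other borrowed ideas}
The continuous-time representation combines time-lines \cite{T2} with Kendall's theorem \cite{K}, as in Sabot and Tarr\`es \cite{ST}. The replicator equation enters as in \cite{P,B,BT}; its orbits converge by \cite{LA}. Our quadratic functional is the usual one for fictitious play in games of identical interest \cite{MS}. The time-reversal inequality is modeled on the fluctuation relation of Crooks \cite{Cr}.

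\subsection{A word about triangles}
We do not settle Volkov's conjecture for loopless graphs with triangles. Assumption \ref{ass} is needed only to build the trap of Proposition \ref{trap}. An edge that lies in a triangle is a poor trap, because the third vertex catches up exponentially fast. Theorem \ref{step2} holds on all graphs of bounded degree.

\subsection{Organization of the paper}
Section \ref{sec:not} sets up continuous time. Section \ref{sec:out} reduces Theorem \ref{main} to two statements and describes where they are proved.

\section{Continuous time and other notation}\label{sec:not}

We write $B_r(K)$ for the set of vertices within distance $r$ of $K$, and $f(K)=\sum_{x\in K}f(x)$. Constants $C,c>0$, and those implied by $\lesssim$, depend only on $D$ unless we say otherwise. ``With high probability'' means with probability tending to $1$ as $n\to\infty$.

Let $X_t$ jump to $y\sim X_t$ at rate $Z_t(y)$, the current weight of $y$. Its jump chain is the VRRW. There is no explosion, since the $k$-th holding rate is at most $D+k$. Let $R_t$ be the number of vertices visited by time $t$, and set
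\[
T_t(x)=\int_0^t\one_{X_s=x}\,ds,\quad S_t(x)=\sum_{y\sim x}T_t(y),\quad N_t(x)=\sum_{y\sim x}Z_t(y),\quad L_t=\max_xS_t(x).
\]
The function $L$ is nondecreasing and $1$-Lipschitz, and
\begin{equation}\label{basic}
\sum_xS_t(x)\leq Dt,\qquad t\leq R_tL_t.
\end{equation}

We realize the weights as $Z_t(x)=Y_x(S_t(x))$, where the \emph{clocks} $Y_x$ are independent Yule processes started at $1$. Each ring of the clock of $x$ moves the walk to $x$. Kendall's theorem \cite{K} states that
\[
Y_x(s)=1+\Pi_x\big(W_x(e^s-1)\big),
\]
where $W_x$ is a standard exponential variable and $\Pi_x$ is an independent unit Poisson process. Hence, given $W$, the walk jumps to $y\sim X_t$ at rate
\[
\omega_t(y):=W_ye^{S_t(y)}.
\]
We call $U_t(y):=\log\omega_t(y)$ the \emph{level} of $y$. Let $(\mathcal F_t)$ be the filtration of the walk, loop jumps included, and let $\mathcal G_t=\mathcal F_t\vee\sigma(W)$.

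A holding period runs from one jump to the next. Let $\xi_{x,j}$ be the length of the $j$-th holding period at $x$, multiplied by its rate $N(x)$. Given the jump chain, these are independent standard exponentials. We complete them with independent copies if $x$ is visited finitely often.

\begin{lemma}\label{expose}
Suppose that a property of $(W_x,\Pi_x,(\xi_{x,j})_j)$ fails with probability at most $p$ for a vertex $x$ whose clock has not started. Then the expected number of vertices at which it fails, within distance $5$ of the first $n$ visited vertices, is at most $Cnp$.
\end{lemma}
\begin{proof}
When the walk first comes within distance $5$ of $x$, we have $S(x)=0$. So these variables are independent of the past. At most $Cn$ vertices are exposed in this way.
\end{proof}

\section{Outline of the proof of Theorem \ref{main}}\label{sec:out}

\subsection{Step 1: the walk cannot remain spread out}

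\begin{theorem}\label{step1}
Under Assumption \ref{ass}, almost surely there are arbitrarily large $t$ with $L_t\geq R_t^3$.
\end{theorem}

\subsection{Step 2: a concentrated walk localizes}

\begin{theorem}\label{step2}
Let $G$ be any connected graph of bounded degree, with or without loops. Almost surely on the event that $L_t\geq R_t^3$ for arbitrarily large $t$, the vector $T_t/t$ converges in $\ell^1$ to a finitely supported limit, and the range is finite.
\end{theorem}

\subsection{Proof of Theorem \ref{main}, assuming Theorems \ref{step1} and \ref{step2}}
By Theorem \ref{step1}, the event in Theorem \ref{step2} has probability one. \qed

\subsection{Technical challenges and methods}

\subsubsection{Theorem \ref{step1}}
Suppose that $n$ vertices have been visited and $L\leq n^3$. The walk spends appreciable time at a vertex only when its level is nearly as high as the levels of its neighbors. This lets us sort the time spent by level, whatever its chronological order. A quadratic inequality then shows that the time spent below level $s$ grows at most linearly in $s$. It follows that many vertices were used for a long time while their level was low.

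Each such place offers a trap, unless a much heavier vertex is already nearby. A heavy vertex nearby forces many jumps whose reversals are very unlikely. Time reversal limits the number of these jumps. So there are too many traps for the walk to avoid them all.

\subsubsection{Theorem \ref{step2}}
We use the frozen resolvent twice. With spectral parameter $1$, it shows that the walk stays near the top level. With a large spectral parameter, it shows that the walk is in equilibrium on each connected cluster of nearly top vertices. Different clusters need not be in equilibrium with one another. We therefore follow each in its own time, where it obeys a gradient flow.

\subsection{Outline of the paper}
Section \ref{sec:one} proves Theorem \ref{step1} from three propositions, which are proved in Section \ref{sec:props}. Section \ref{sec:two} proves Theorem \ref{step2}. The appendices contain two deterministic lemmas.

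\section{Proof outline for Theorem \ref{step1}}\label{sec:one}

\subsection{Parameters and a good event}
Let $\theta_n$ be the first time with $R_t=n$, and put
\[
\theta=\theta_n\wedge n^4,\qquad \cE_n=\{\theta_n<\infty,\ L_{\theta_n}\leq n^3\}.
\]
By \eqref{basic}, $\theta=\theta_n$ on $\cE_n$. We will show that $\P(\cE_n)\to0$. Throughout, $n$ is large. Set $\beta=1/(36D)$, $\gamma=\beta/10$, and
\[
h=\eta\log n,\quad\delta=e^{-h},\quad a=9Dh,\quad\sigma=D(a+20h),\quad s_0=6\sigma,
\]
where $\eta=\eta(D)>0$ is chosen so that $s_0+12h=\frac\gamma4\log n$.

Call $x$ \emph{irregular} if $W_x<e^{-h}$, and \emph{regular} otherwise. Let $\Omega_n$ be the event that, among the vertices within distance $5$ of the range at time $\theta$, at most $ne^{-h/2}$ are irregular, and all satisfy
\[
n^{-2}\leq W_x\leq e^h,\qquad\sup_j\frac1j\sum_{i\leq j}\xi_{x,i}\leq e^h,\qquad e^{-h}\leq\frac{1+\Pi_x(u)}{1+u}\leq e^h\quad(u\geq0).
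\]
At a given vertex, the displayed conditions fail with probability at most $n^{-2}+C\exp(-ce^h)$. By Lemma \ref{expose} and Markov's inequality, $\Omega_n$ holds with high probability.

On $\Omega_n$, these vertices satisfy, for $t\leq\theta$,
\begin{equation}\label{compare}
e^{-2h}\omega_t(x)\leq Z_t(x)\leq e^h(1+\omega_t(x)),\qquad\int_0^tN_u(x)\,dT_u(x)\leq e^hZ_t(x).
\end{equation}
The last bound holds because at most $Z_t(x)$ holding periods at $x$ have begun by time $t$. If $T_t(x)-T_s(x)\geq\delta$ and $y\sim x$, it gives $\delta Z_s(y)\leq e^hZ_t(x)$. Therefore, for $s<t\leq\theta$,
\begin{equation}\label{nearmax}
T_t(x)-T_s(x)\geq\delta,\ \ y\sim x\quad\Longrightarrow\quad U_s(y)\leq U_t(x)^++6h.
\end{equation}

\subsection{Three ingredients}
A \emph{core} is an edge $e=\{x,y\}$ in case (a), and a single vertex $e=\{x\}$ in case (b). Let $\tau_e$ be the hitting time of $B_1(e)$.

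\begin{prop}\label{trap}
Let $b\geq b_0(D)$. Suppose that at time $\tau_e<\infty$ we have $Z\leq b$ on $B_2(e)$ and $Z\leq e^b$ on $B_3(e)$. Then, given $\mathcal F_{\tau_e}$, the walk stays in $B_2(e)$ forever with probability at least $b^{-18D}$.
\end{prop}

An ordered pair $(x,z)$ of distinct neighbors is \emph{$(p,q)$-marked} at time $t$ if
\[
\omega_t(x)\leq p,\qquad\omega_t(z)\leq p,\qquad\sum_{w\sim z}\omega_t(w)\geq q.
\]
Let $J_t$ count the jumps $x\to z$ up to time $t$ that are made while $(x,z)$ is marked.

\begin{prop}\label{marked}
Let $p,q$ be deterministic, with $1\leq p\leq n$ and $r:=q/(p^2e^{4h})\geq e$. There is $C_0=C_0(D)$ such that
\[
\P\Big(\cE_n\cap\Omega_n\cap\Big\{J_\theta>1+\frac{C_0\,n\log n}{\log r}\Big\}\Big)\to0.
\]
\end{prop}

For $0<u\leq T_\theta(x)$, let $t(x,u)$ be the first time at which $T(x)=u$. Put $\ell(x,u)=U_{t(x,u)}(x)$, the level at which this bit of time is spent. It is nondecreasing and left-continuous in $u$. Call $x$ \emph{strong} if $T_\theta(x)\geq a+1$. Call $x$ \emph{low} if $T_\theta(x)\geq a$ and $\ell(x,a)\leq s_0$.

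\begin{prop}\label{reorder}
On $\cE_n\cap\Omega_n$,
\[
\#\{\text{strong vertices}\}\lesssim(\log n)^2\big(\#\{\text{low vertices}\}+ne^{-h/3}\big).
\]
\end{prop}

\subsection{Proof of Theorem \ref{step1}, assuming Propositions \ref{trap}--\ref{reorder}}
We work on $\cE_n\cap\Omega_n$ and discard events of vanishing probability. Call a core \emph{good} if $\tau_e\leq\theta$ and $Z_{\tau_e}\leq n^\gamma$ on $B_2(e)$. Call a visited vertex $x$ \emph{clear} if $Z\leq n^\gamma$ on $B_2(x)$ at the first visit to $x$. Weights increase, so a core whose vertices are clear is good.

\subsubsection{Ripe vertices}
Call $x$ \emph{ripe} if at some time $t\leq\theta$ we have $T_t(x)\geq3h$ and $U_t\leq s_0+12h$ on $B_1(x)$. We claim that a low vertex $x$ with $B_2(x)$ regular belongs to a core of ripe vertices.

Put $t'=t(x,a-\delta)$. By \eqref{nearmax}, $U_{t'}\leq s_0+6h$ on $B_1(x)$. So $x$ is ripe, which proves the claim in case (b). In case (a), the neighbors of $x$ have level at least $a-1-h$ at time $t(x,a-2\delta)$. By \eqref{nearmax} again, $S_{t'}(x)\geq a-9h\geq4Dh$. Hence some $y\sim x$ has $T_{t'}(y)\geq4h$. Applying \eqref{nearmax} to the last $\delta$ units of time spent at $y$ before $t'$ shows that $y$ is ripe.

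\subsubsection{Most ripe vertices are clear}
Take $p=n^{\gamma/4}$ and $q=n^\gamma e^{-2h}$, so that $r\geq e$. Let $x$ be ripe at time $t$ but not clear, with $B_1(x)$ regular. Up to time $t$ we have $\omega\leq p$ and $Z<n^\gamma$ on $B_1(x)$. So there is a path $x\sim z\sim w$, with $w$ at distance $2$ from $x$, such that $Z(w)>n^\gamma$ at the first visit to $x$. By \eqref{compare}, $(x,z)$ is marked from that visit until time $t$.

Let $\cA$ be the $\mathcal G$-compensator of $J$. Since $\omega(z)\geq e^{T(x)-h}$, the vertex $x$ contributes at least $\int_0^{3h}e^{u-h}du\geq e^h$ to $\cA_\theta$. The process $\exp((1-e^{-1})\cA-J)$ is a supermartingale, so $\cA_\theta\leq2J_\theta+2n$ with high probability. By Proposition \ref{marked}, there are at most $Cne^{-h}\log n$ such vertices $x$. Together with the previous claim, this gives
\begin{equation}\label{lowgood}
\#\{\text{low vertices}\}\lesssim\#\{\text{good cores}\}+ne^{-h/3}.
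\end{equation}

If a visited vertex $v$ has no strong vertex within distance $4$, then $S_\theta\leq D(a+1)$ on $B_3(v)$. By \eqref{compare}, every core containing $v$ is then good. Thus $n\lesssim\#\{\text{strong vertices}\}+\#\{\text{good cores}\}$. Proposition \ref{reorder} and \eqref{lowgood} now give
\begin{equation}\label{manygood}
\#\{\text{good cores}\}\geq cn/(\log n)^2.
\end{equation}

\subsubsection{There cannot be so many good cores}
Define \emph{trials} inductively. A trial starts at the next time $\tau_e$ of a good core $e$, with ties broken by a fixed rule. It ends when the walk leaves $B_2(e)$. Only $C$ cores have their time $\tau_e$ during any one trial. By \eqref{manygood}, at least $k:=cn/(\log n)^2$ trials are completed by time $\theta$.

A trial is of type 1 if $Z_{\tau_e}\leq\exp(n^\beta)$ on $B_3(e)$, and of type 2 otherwise. By Proposition \ref{trap} with $b=n^\beta$, a trial of type 1 never ends, with conditional probability at least $n^{-1/2}$. So the probability that $k/2$ of them are completed tends to $0$.

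In a trial of type 2, some $v$ at distance $3$ from $e$ has $Z(v)>\exp(n^\beta)$. Choose $z\sim w\sim v$ with $z\in B_1(e)$. There is a route of at most four steps that stays in $B_1(e)$ until its last step $z\to w$. The walk follows it with conditional probability at least $(D(n^\gamma+4))^{-4}\geq n^{-5\gamma}$. By \eqref{compare}, that last jump is marked for
\[
p=n^{2\gamma},\qquad q=e^{-2h}\exp(n^\beta).
\]
Suppose that $k/2$ trials of type 2 are completed. Comparison with a binomial variable gives $J_\theta\geq kn^{-5\gamma}/4=kn^{-\beta/2}/4$, outside an event of vanishing probability. But $\log r\geq n^\beta/2$, so Proposition \ref{marked} gives $J_\theta\lesssim n^{1-\beta}\log n$. These bounds are incompatible.

Hence $\P(\cE_n)\to0$. By Fatou's lemma, almost surely $\cE_n$ fails for infinitely many $n$. This proves the theorem when the range is infinite. When the range is finite, $L_t\to\infty$ by \eqref{basic}. \qed

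\section{Proofs of Propositions \ref{trap}, \ref{marked} and \ref{reorder}}\label{sec:props}

\subsection{Proof of Proposition \ref{trap}}
Write $e=\{x,y\}$, with $y=x$ in case (b), and let $F_i$ be the set of vertices at distance $i$ from $e$. Assumption \ref{ass} gives the following property, and the same with $x$ and $y$ exchanged:
\begin{equation}\label{dominate}
\text{if }z\sim x,\text{ then every neighbor of $z$ in $B_1(e)$ is a neighbor of }y.
\end{equation}

At time $\tau_e$ we have $Z\leq2$ on $B_1(e)$. Put $k=\lceil b^4\rceil$. We ask the walk to step to $e$ and to remain there until $Z(x),Z(y)\in\{k,k+1\}$. This has probability at least
\[
\frac1{Db}\prod_{j\leq k}\Big(1+\frac{2D}j\Big)^{-2}\geq cb^{-1-16D}.
\]
Now restart time, $T$, $S$, the variables $\xi$, and the clocks, each clock from its current value. For $K=K(D)$ and $b$ large, the following all hold with probability at least $1/2$.
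\begin{enumerate}
\item For $v\in e$ and all $s$, $\frac12ke^s\leq Y_v(s)\leq2ke^s$.
\item For all $s$, $e^s/K\leq Y_v(s)\leq Ke^s$ on $F_1$, and $Y_v(s)\leq Kbe^s$ on $F_2$.
\item For $v\in F_1\cup F_2$ and all $j$, $\sum_{i\leq j}\xi_{v,i}\leq Kj$.
\item No clock in $F_2$ rings before $b^{-3/2}$, and no clock in $F_3$ rings before $e^{-2b}$.
\end{enumerate}
For (1) and (2), use Doob's inequalities for the martingale $e^{-s}Y_v(s)$ and the positivity of its limit. Item (3) follows from the law of large numbers. Item (4) follows from the bounds on the starting values. Assume (1)--(4). We argue up to the first time $\zeta$ at which $T(F_2)=1$ or $F_3$ is visited.

Let $z\in F_1$ with $z\sim x$. By \eqref{dominate}, $S(z)\leq S(y)+1$, so $Z(z)\leq6KZ(y)/k$. Each departure from $x$ is an arrival at a neighbor of $x$. In case (a) this yields $Z(x)\leq N(x)+2\leq2Z(y)$, and symmetrically $Z(y)\leq2Z(x)$. In both cases we conclude that
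\[
|S_t(x)-S_t(y)|\leq3,\qquad S_t(x)+S_t(y)\geq t-1.
\]

For $z\in F_1$ we now have $Z(z)\leq Ce^{S(x)}$ and $N(z)\geq cke^{S(x)}$. By (3), the walk spends time at most $C/k$ at $z$ in each unit interval. Thus $T_t(F_1)\leq C(1+t)/k$. By (4), $F_2$ is not visited before time $b^2$.

For $t\geq b^2$ we have $T_t(x)\geq S_t(y)-T_t(F_1)\geq t/3$, and likewise for $y$. So $S_t\geq t/3$ on $F_1$. Each $w\in F_2$ therefore has $N_t(w)\geq e^{t/3}/K$ and $Z_t(w)\leq Cbe^{C(1+t)/k}$. By (3), the time spent in $F_2$ during $[t,t+1]$ is at most $Cbe^{-t/4}$. Hence
\[
T(F_2)\leq Cbe^{-b^2/4}<e^{-2b}.
\]
By (4), $F_3$ is not visited. So $\zeta=\infty$, and the walk stays in $B_2(e)$. \qed

\subsection{Proof of Proposition \ref{marked}}

\subsubsection{Time reversal}
In this proof we ignore loop jumps, which do not affect $(X,T)$. Fix a finite connected set $K\ni o$ and put $\Lambda=B_1(K)$. For $x\in K$ and $u\in\mathbb R^\Lambda$, let $\P^*_{x,u}$ be the law of the walk $X^*$ that starts at $x$, jumps to a neighbor $y$ at rate $\exp(u(y)-S^*_s(y))$, and is killed on leaving $K$. Here $S^*$ is computed from the occupation times of $X^*$.

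Let $\Phi\geq0$ be a function of the path on $[0,t]$ and of $U_0|_\Lambda$, vanishing unless the path has range $K$. We claim that
\begin{equation}\label{reversal}
\E\,\Phi(X,U_0)\leq\sum_{x\in K}\int_{\mathbb R^\Lambda}e^{u(x)}\,\E^*_{x,u}\Phi\big(X^*_{t-\cdot},\,u-S^*_t\big)\,du.
\end{equation}

Consider a path through $x_0=o,x_1,\dots,x_k$ with jump times $t_1<\dots<t_k$. Given $U_0$, its density is $\prod_{i=1}^k\omega_{t_i}(x_i)$ times the exponential of minus the integrated jump rate. Under $\P^*_{x_k,U_t}$, the reversed path sees the same rates in the opposite order. Its density is $\prod_{i=1}^k\omega_{t_i}(x_{i-1})$ times the same exponential. Since $\omega$ is nondecreasing, the ratio of the first density to the second is at most $\omega_t(x_k)/\omega_0(o)$.

For a fixed path, $U_0\mapsto U_t$ is a translation and preserves Lebesgue measure. Each $U_0(y)$ has density $\pi(v)=\exp(v-e^v)$. This satisfies $\pi\leq1$, and $e^{-v}\pi(v)\leq1$, which we use at $y=o$. The claim follows.

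\subsubsection{The backward compensator}
Define
\[
\cA^*_t=\int_0^t\sum_{x}\omega_s(x)\one\{(x,X_s)\text{ is marked at time }s\}\,ds.
\]
In the reversed path, $J_t$ counts the jumps $z\to x$ made while $(x,z)$ is marked, and $\cA_t^*$ is the $\P^*$-compensator of this count. Hence
\begin{equation}\label{backmg}
\E^*_{x,u}\big[r^{J_t}e^{-(r-1)\cA^*_t}\big]\leq1.
\end{equation}
On $\Omega_n$, while some pair $(x,z)$ is marked, \eqref{compare} gives $N(z)\geq e^{-2h}q$ and $Z(z)\leq2pe^h$. By the last bound in \eqref{compare}, the time spent at $z$ in this situation is at most $2pe^{4h}/q$. Summing over visited $z$ gives $\cA^*_\theta\leq2Dn/r$.

\subsubsection{Conclusion}
Marked jumps occur at rate at most $Dp$, and only when $\omega_t(X_t)\leq p$. So for an integer $j\geq1$,
\[
\P(\cE_n\cap\Omega_n\cap\{J_\theta\geq j\})\leq Dp\int_0^{n^4}\P(\mathcal H_t)\,dt.
\]
Here $\mathcal H_t$ is the event that
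\[
\omega_t(X_t)\leq p,\qquad J_t\geq j-1,\qquad\cA^*_t\leq2Dn/r,\qquad R_t\leq n,
\]
and that $-2\log n\leq U_t\leq2n^3$ on the range and its neighbors.

Apply \eqref{reversal} and \eqref{backmg}. There are at most $C^n$ choices of $K$ and $n$ choices of $x$. The vector $u$ ranges over a set of volume at most $(3n^3)^{(D+1)n}$, and $e^{u(x)}\leq p$. The probability above is therefore at most
\[
\exp\big(Cn\log n-(j-1)\log r\big).
\]
This proves the proposition. \qed

\subsection{Proof of Proposition \ref{reorder}}
For $s\geq0$, call $(x,u)$ \emph{counted} if $a\leq u\leq T_\theta(x)$ and $\ell(x,u)\leq s$. Let $M_s(x)$ be the length of the interval of counted $u$, and let $M(s)=\sum_xM_s(x)$. Put $\varrho=ne^{-h/3}$. For $s\geq s_0$ we bound
\[
\Xi(s)=\sum_y\sum_{x\sim y}M_s(x)M_s(y)
\]
from both sides.

\subsubsection{Upper bound}
Fix $y$, and let $t$ be the latest of the times $t(x,a+M_s(x)-\delta)$ over $x\sim y$ with $M_s(x)>0$. Then $S_t(y)\geq\sum_{x\sim y}M_s(x)$, while \eqref{nearmax} gives $U_t(y)\leq s+6h$. Hence
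\begin{equation}\label{cap}
\sum_{x\sim y}M_s(x)\leq s+6h-\log W_y.
\end{equation}
In particular $M_s(x)\leq s+3\log n$ for all $x$. Treating regular and irregular $y$ separately, we obtain
\begin{equation}\label{upper}
\Xi(s)\leq(s+7h)M(s)+\tfrac12\varrho s.
\end{equation}

\subsubsection{Little time is spent in a narrow band of levels}
We claim that
\begin{equation}\label{band}
u<u',\ \ \ell(y,u)\geq8h\quad\Longrightarrow\quad u'-u\leq\ell(y,u')-\ell(y,u)+13h.
\end{equation}
We may assume $u'-u>\delta$. During the last unit increase of $S(y)$ before $t(y,u)$, some $w\sim y$ is occupied for time at least $1/D\geq\delta$. By \eqref{nearmax}, its level at time $t(y,u)$ is at least $\ell(y,u)-6h-1$. By time $t(y,u'-\delta)$ this level has risen by at least $u'-u-\delta$. By \eqref{nearmax} again, it is then at most $\ell(y,u')+6h$. This proves \eqref{band}.

\subsubsection{Lower bound}
The quantity $\Xi(s)$ is the measure of ordered pairs of counted points $(x,u),(y,v)$ with $x\sim y$. By symmetry, it is twice the measure of those pairs with $t(y,v)<t(x,u)$.

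Suppose that $(x,u)$ and $(x,u+\delta)$ are both counted. By \eqref{nearmax}, all time spent at a neighbor $y$ before $t(x,u)$ was spent at level at most $s+6h$. By \eqref{band}, at most $a+19h$ of it is not counted. So the earlier counted points adjacent to $x$ have measure at least
\[
S_{t(x,u)}(x)-D(a+19h)\geq\ell(x,u)-\sigma.
\]
The requirement on $u+\delta$ removes length at most $\delta$ at each of $n$ vertices. Consequently
\begin{equation}\label{lower}
\Xi(s)\geq2\sum_x\int_{\text{counted}}(\ell(x,u)-\sigma)^+du-2\delta ns=2(s-\sigma)M(s)-2\int_\sigma^sM(v)\,dv-2\delta ns.
\end{equation}

\subsubsection{Linear growth}
By \eqref{upper} and \eqref{lower},
\[
(s-3\sigma)M(s)\leq F(s):=2\int_\sigma^sM(v)\,dv+\varrho s\qquad(s\geq s_0).
\]
So the derivative of $F(s)/(s-3\sigma)^2$ is at most $\varrho/(s-3\sigma)^2$. Integrating from $s_0=6\sigma$ gives
\begin{equation}\label{linear}
M(s)\lesssim s\,(M(s_0)+\varrho)\qquad(s\geq s_0).
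\end{equation}

Let $x$ be strong but not low. Its levels $\ell(x,a+i\delta)$, for $0\leq i\leq1/\delta$, lie in $(s_0,2n^3]$. They cannot double at every step. So there is $u$ such that $v:=\ell(x,u)>s_0$ and $\ell(x,u+\delta)\leq2v$. Before $t(x,u)$, the neighbors of $x$ were occupied for time at least $v-h$. By \eqref{nearmax}, this happened at levels at most $3v$. Thus
\[
\sum_{y\sim x}M_{3v}(y)\geq v-h-Da\geq v/2.
\]
By \eqref{linear}, at most $C(M(s_0)+\varrho)$ vertices $x$ have $v$ in a given dyadic interval. There are $O(\log n)$ such intervals. Finally, only low vertices contribute to $M(s_0)$, and each contributes $O(\log n)$ by \eqref{cap}. \qed

\section{Proof of Theorem \ref{step2}}\label{sec:two}

\subsection{Setup for the resolvents}
For a large integer $k$, put $\chi=(\log k)^2$. Let $\zeta_k$ be the first time at which $R_t\geq k^2/2$, or some vertex within distance $5$ of the range has $|\log W|>\chi$.

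New vertices are found at $\mathcal F$-rate at most $D$. Also, a clock fails to ring in $(i,i+1)$ with probability $\E e^{-Y(i)}\leq e^{-i}$. By Lemma \ref{expose} and Borel--Cantelli, the following holds almost surely for all large $k$.
\begin{itemize}
\item[$(*)$] We have $\zeta_k>3k$. Every vertex within distance $5$ of the range at time $3k$ has a clock that rings in $(i,i+1)$ for all integers $i\geq\chi$.
\end{itemize}

We condition on $W$. Before $\zeta_k$, the walk lives on the finite graph $B_{k^2}(o)$, where its generator and frozen resolvent are
\[
\cL_tf(x)=\sum_{y\sim x}\omega_t(y)(f(y)-f(x)),\qquad\cR_{\lambda,t}=(\lambda-\cL_t)^{-1}.
\]
At any moment at most $D$ levels move, each at unit speed. So Lemma \ref{forest} gives
\begin{equation}\label{slow}
|\partial_t\cR_{\lambda,t}(x,y)|\leq D^2\,\cR_{\lambda,t}(x,y).
\end{equation}
If $f_t$ is adapted and Lipschitz in $t$, and $g_t=\cR_{\lambda,t}f_t$, then Dynkin's formula reads
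\begin{equation}\label{dynkin}
dg_t(X_t)=(\lambda g_t-f_t+\partial_tg_t)(X_t)\,dt+d\mathcal M_t.
\end{equation}
The martingale $\mathcal M$ has bracket $\int(\cL_tg_t^2-2g_t\cL_tg_t)(X_t)\,dt$.

\subsection{The walk stays near the top level}

\begin{lemma}\label{descent}
Let $s$ be a $\mathcal G$-stopping time. On $\{s<\zeta_k,\ U_s(X_s)\geq4\chi\}$,
\[
\E\Big[\int_s^{(s+2)\wedge\zeta_k}\one\{U_u(X_u)\leq U_s(X_s)-\chi\}\,du\ \Big|\ \mathcal G_s\Big]\lesssim k^2e^{-\chi}.
\]
\end{lemma}
\begin{proof}
Let $F$ consist of the vertices at distance at least $3$ from the range at time $s$, together with the other vertices $y$ that have $U_s(y)\leq U_s(X_s)-\chi$. It suffices to bound the time spent in $F$. Put $g_u=\cR_{1,u}\one_F$ and $\nu=1+D^2$. By \eqref{slow} and \eqref{dynkin},
\[
e^{-\nu(u-s)}g_u(X_u)+\int_s^ue^{-\nu(v-s)}\one_F(X_v)\,dv
\]
is a supermartingale. So the expectation in the lemma is at most $Cg_s(X_s)$.

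Reversibility gives $\cR_{1,s}(X_s,y)\leq\omega_s(y)/\omega_s(X_s)$. Each of the $O(k^2)$ vertices of $F$ within distance $2$ of the range thus contributes at most $e^{-\chi}$. To reach the rest of $F$, the frozen chain must hit one of $O(k^2)$ vertices $y$ at distance exactly $3$. At $y$ and its neighbors, $\omega_s=W\leq e^\chi$. The chance of hitting $y$ before an independent standard exponential time is
\[
\frac{\cR_{1,s}(X_s,y)}{\cR_{1,s}(y,y)}\leq e^{-3\chi}(1+De^\chi).
\]
Summing over $y$ finishes the proof.
\end{proof}

\begin{lemma}\label{lag}
Almost surely the following holds for all large $t$ and all $\kappa\in(0,1]$. If $L_t\geq\kappa t$ and $\kappa^2t\geq(\log t)^3$, then
\[
S_s(X_s)\geq L_t-\kappa^{-1}(\log t)^3
\]
for all $s\in[t-1,t]$ outside a set of measure $e^{-(\log t)^2/4}$.
\end{lemma}
\begin{proof}
Take $k=\lceil t\rceil$. For each integer $0\leq j\leq2k$, let $t_0$ be the first time with $U_s(X_s)\geq j$. Inductively, put $u_i=U_{t_i}(X_{t_i})$, and let $t_{i+1}$ be the first time $s\geq t_i+1$ with $U_s(X_s)\geq u_i-\chi$.

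By Lemma \ref{descent}, Markov's inequality and Borel--Cantelli, the following holds for all large $k$ and all $j,i$. If $t_i\leq k$ and $u_i\geq4\chi$, then the walk spends time at most $e^{-\chi/2}$ in $[t_i,t_i+2]$ at levels at most $u_i-\chi$. In particular $t_{i+1}\leq t_i+2$.

Choose $j=\lfloor L_t-3\chi\rfloor$. A vertex attaining $L_t$ has $S_{t-1}\geq L_t-1$, so $(*)$ gives $t_0\leq t-1$. By \eqref{basic}, at most $\mu:=2D/\kappa$ vertices have $S_t\geq L_t/2$. Our hypotheses give $(\mu+10)\chi\leq L_t/2$ for large $t$.

Each new strict minimum of the sequence $(u_i)$ is at most $\chi$ below the previous one. It is also attained at a new vertex, because levels never decrease. The first $\lfloor\mu\rfloor+1$ such minima, counting $u_0$, would all occur at vertices with $S_t\geq L_t/2$ if they occurred by time $t$. This is impossible. Hence $u_i\geq j-\mu\chi$ whenever $t_i\leq t$.

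At most three intervals $[t_i,t_{i+1}]$ cover $[t-1,t]$. So $S_s(X_s)\geq L_t-(\mu+7)\chi$ there, outside a set of measure $3e^{-\chi/2}$.
\end{proof}

\subsection{Averaging on a cluster}
For a finite set $K$, write $v_s(x)=\omega_s(x)/\omega_s(K)$ for $x\in K$.

\begin{lemma}\label{average}
Almost surely, for every $m$, the following holds for all large $k$. Let $K$ be a connected set of at most $m$ vertices that has been visited by time $s$, and let $s\leq s'\leq3k$. If
\[
\max_K\omega\leq e^{-2\chi}(\min_K\omega)^2\quad\text{throughout }[s,s'],
\]
then for each $x\in K$,
\[
\Big|T_{s'}(x)-T_s(x)-\int_s^{s'}v_u(x)\,dT_u(K)\Big|\leq e^{-\chi/4}.
\]
\end{lemma}
\begin{proof}
Take $\lambda=e^\chi$, $f_u=\one_x-v_u(x)\one_K$ and $g_u=\cR_{\lambda,u}f_u$. Then $|g|\leq1/\lambda$ and $|\cL g|\leq2$. By \eqref{slow}, $|\partial_ug|\lesssim1/\lambda$.

Start \eqref{dynkin} when the walk finds its $i$-th vertex, and take $K$ to contain that vertex. Stop at $3k\wedge\zeta_k$. Dynkin's formula for $g^2$ bounds the expected integral of $\cL g^2$ by $Ck/\lambda^2$. So the expected bracket of $\mathcal M$ is at most $Ck/\lambda$. There are $O_m(k^2)$ choices of $(i,K,x)$. By Doob's inequality and Borel--Cantelli, $\sup|\mathcal M|\leq\lambda^{-1/3}$ for all of them, once $k$ is large.

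It remains to bound $\lambda g$. Write $\cR_{\lambda,u}(z,y)=\Gamma(z,y)\omega_u(y)$. Then
\[
g_u(z)=v_u(x)\sum_{y\in K}\omega_u(y)\big(\Gamma(z,x)-\Gamma(z,y)\big).
\]
Joining $x$ to $y$ within $K$ and using Lemma \ref{forest}, we get $|g_u|\leq m\max_K\omega_u/(\min_K\omega_u)^2$. So $\lambda|g_u|\leq me^{-\chi}$ on $[s,s']$. Integrating \eqref{dynkin} proves the lemma.
\end{proof}

The rest of the argument is deterministic until its last paragraph. Fix a sample path that satisfies $(*)$ and Lemmas \ref{lag} and \ref{average}, and on which $L_t\geq R_t^3$ for arbitrarily large $t$.

\subsection{The top level grows linearly}
Put $\cQ_t=t^{-2}\sum_xT_t(x)S_t(x)$. Then $0\leq\cQ_t\leq L_t/t\leq1$. Also $(t^2\cQ_t)'=2S_t(X_t)$, so
\begin{equation}\label{fp}
\cQ_t'=\frac2{t^2}\Big[(L_t-t\cQ_t)-(L_t-S_t(X_t))\Big].
\end{equation}

Choose a large $t_*$ with $L_{t_*}\geq R_{t_*}^3$, and define $\kappa$ by $L_{t_*}=16\kappa t_*$. By \eqref{basic}, $t_*\leq L_{t_*}^{4/3}$, which gives $\kappa^2t_*\geq t_*^{1/2}/256$. On $[t_*,2t_*]$ we have $L_t\geq8\kappa t$, so Lemma \ref{lag} applies. It gives $S_t(X_t)\geq\frac34L_{t_*}$ for most of that interval. Hence $\cQ_{2t_*}\geq4\kappa$.

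As long as $L_t\geq\kappa t$, Lemma \ref{lag} and \eqref{fp} show that $\cQ$ has lost at most
\[
C\kappa^{-1}(\log t_*)^3/t_*\leq2\kappa
\]
since time $2t_*$. But then $L_t\geq t\cQ_t\geq2\kappa t$. By continuity, this holds for all $t\geq2t_*$.

The negative term in \eqref{fp} is therefore integrable. So $\cQ_t$ converges to some $Q>0$, and $\int^\infty t^{-2}(L_t-t\cQ_t)\,dt<\infty$. The function $L_t-t\cQ_t$ is nonnegative and Lipschitz, so it is $o(t)$. We conclude that
\begin{equation}\label{slope}
L_t/t\to Q>0.
\end{equation}

From now on, constants may depend on $Q$. We call a quantity \emph{negligible} if it is $O(t^{-j})$ for every $j$. By Lemma \ref{lag}, the time in $[t,2t]$ at which $L_s-S_s(X_s)>(\log t)^4$ is negligible.

\subsection{The walk on one window of time}
Put $\varepsilon=Q/20$, and let
\[
I=[t,(1+\varepsilon)t],\qquad\mathcal B=\{x:S_t(x)\geq(Q-2\varepsilon)t\}.
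\]
By \eqref{basic}, $|\mathcal B|\leq2D/Q$. During $I$, vertices outside $\mathcal B$ have $S\leq(Q-\varepsilon)t$, so the time spent outside $\mathcal B$ is negligible. Levels in $\mathcal B$ stay between $(Q-3\varepsilon)t$ and $(Q+2\varepsilon)t$. By $(*)$, every vertex of $\mathcal B$ has been visited by time $t$. So Lemma \ref{average} applies on $I$ to each connected component $K$ of $\mathcal B$.

\subsubsection{Own time}
The \emph{own time} of $K$ is $r=T_s(K)-T_t(K)$. Let $A$ be the adjacency matrix of $K$, and put $H(v)=\langle v,Av\rangle\in[0,1]$. Every neighbor of $K$ in $\mathcal B$ lies in $K$. So Lemma \ref{average} shows that $U|_K$ solves $dU/dr=Av$ in integrated form, up to a negligible error.

The exact equation implies
\[
\frac d{dr}\log\omega(K)=H(v),\qquad\frac{dv(x)}{dr}=v(x)\big((Av)(x)-H(v)\big).
\]
In the variables $y=\sqrt v$, the second equation is the gradient flow of Appendix \ref{app:flow}. By Gronwall's inequality, our process follows these equations with negligible error over each unit of own time. In particular, $H(v)$ is nondecreasing up to a negligible error.

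Let $s_K$ be the supremum of the times $s\in I$ with $X_s\in K$ and $L_s-S_s(X_s)\leq(\log t)^4$. Set $s_K=t$ if there are none. The own time after $s_K$ is negligible. Given $s<s_K$, the levels on $K$ change negligibly until the next such time, while $L$ does not decrease. Therefore
\begin{equation}\label{keepup}
\log\omega_s(K)=L_s+O((\log t)^4)\qquad(t\leq s<s_K).
\end{equation}

\subsubsection{The share of each cluster is nearly constant}
Parametrize $I$ by $s=(1+\varepsilon\rho)t$, with $\rho\in[0,1]$. Divide own times, and increments of $\log\omega(K)$, by $\varepsilon t$. Along any sequence $t\to\infty$, pass to a subsequence along which the number of components is fixed and the following converge for each $K$.
\begin{itemize}
\item The own time converges uniformly to a Lipschitz function $\alpha_K(\rho)$.
\item The increment of $\log\omega(K)$, as a function of own time, converges to a function $\Psi_K$. It is convex, with slopes in $[0,1]$.
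\item The parameter of $s_K$ converges to some $\rho_K$.
\end{itemize}
By \eqref{slope} and \eqref{keepup}, $\Psi_K(\alpha_K(\rho))=Q\rho$ on $[0,\rho_K]$. Also, $\alpha_K$ is constant on $[\rho_K,1]$. Hence $\alpha_K$ is concave. Since $\sum_K\alpha_K(\rho)=\rho$, every $\alpha_K$ is linear.

So there are two cases. Either $\rho_K=0$, and we call $K$ \emph{idle}. Or $\rho_K=1$, and we call $K$ \emph{active}. In the active case, $\alpha_K$ and $\Psi_K$ are both linear with slope at least $Q$. Since $H(v)$ is nondecreasing up to negligible errors, it then converges to the slope of $\Psi_K$, uniformly for $\rho\in[\frac1{20},\frac{19}{20}]$.

The sequence was arbitrary. So, for all large $t$, each component is of one of two kinds.
\begin{itemize}
\item Its own time for $\rho\geq\frac1{20}$ is negligible.
\item We have $s_K\geq(1+\frac{19}{20}\varepsilon)t$. Each $\rho$-interval of length $\frac1{20}$ contains own time at least $ct$. On $[\frac1{20},\frac{19}{20}]$, the function $H(v)$ is at least $Q/2$ and has oscillation $o(1)$.
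\end{itemize}

\subsubsection{A polynomial rate}
Let $I^\circ$ be the part of $I$ with $\rho\in[\frac1{10},\frac9{10}]$. Up to isomorphism, only finitely many graphs $K$ occur. For a component of the second kind, Lemma \ref{loj} gives a probability vector $p_K$ with $v=p_K+O(t^{-c})$ on $I^\circ$. By \eqref{keepup}, for $s<s'$ in $I^\circ$,
\[
H(p_K)\big(T_{s'}(K)-T_s(K)\big)=L_{s'}-L_s+O(t^{1-c}).
\]
These own times add up to $s'-s$, up to a negligible error. So the share of $K$ is proportional to $1/H(p_K)$, up to the same error $O(t^{1-c})$. By Lemma \ref{average}, there is thus a probability vector $p^{(t)}$ on $\mathcal B$ such that
\begin{equation}\label{window}
\big\|T_{s'}-T_s-(s'-s)p^{(t)}\big\|_1\lesssim t^{1-c}\qquad(s<s'\text{ in }I^\circ).
\end{equation}

\subsection{Conclusion}
Use the windows that start at $t_i=(1+\varepsilon/2)^i$. Consecutive sets $I^\circ$ overlap in length at least $\varepsilon t_i/4$. So \eqref{window} gives $\|p^{(t_{i+1})}-p^{(t_i)}\|_1\lesssim t_i^{-c}$, which is summable. Hence $p^{(t_i)}$ converges in $\ell^1$ to a probability vector $p$, whose support $P$ has at most $2D/Q$ vertices. By \eqref{window}, $T_t/t\to p$ in $\ell^1$.

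Uniformly over $x\notin B_1(P)$, we have $S_t(x)\leq t-T_t(P)=o(t)$. By \eqref{slope} and Lemma \ref{lag}, the total time spent outside $B_1(P)$ is finite.

For any fixed finite set $P'$, new vertices outside $B_2(P')$ are found at $\mathcal F$-rate at most $D\one\{X_t\notin B_1(P')\}$. Almost surely, only finitely many are found when this rate has a finite integral. There are countably many sets $P'$, so we may take $P'=P$. The range is therefore finite. \qed

\appendix

\section{Deterministic estimates for the resolvent}

\begin{lemma}\label{forest}
Consider a finite connected graph with degrees at most $D$ and positive weights $\omega$. Let $\cL f(x)=\sum_{y\sim x}\omega(y)(f(y)-f(x))$ and $\cR_\lambda=(\lambda-\cL)^{-1}$, where $\lambda>0$. Then
\[
\Big|\frac{\partial\log\cR_\lambda(x,y)}{\partial\log\omega(z)}\Big|\leq D.
\]
The kernel $\Gamma(x,y)=\cR_\lambda(x,y)/\omega(y)$ is symmetric, and for $x\sim y$ and every $z$,
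\[
|\Gamma(z,x)-\Gamma(z,y)|\leq\frac1{\omega(x)\omega(y)}.
\]
\end{lemma}
\begin{proof}
Consider rooted spanning forests with edges directed toward the roots. Give such a forest the weight $\lambda^{\#\text{roots}}\prod_{u\to w}\omega(w)$. The matrix-forest theorem \cite{CA} states that $\lambda\cR_\lambda(x,y)$ is the total weight of the forests in which $x$ has root $y$, divided by the total weight of all forests. Both totals are polynomials in $\omega(z)$ of degree at most $D$ with nonnegative coefficients. So both logarithmic derivatives lie in $[0,D]$, which gives the first bound.

Next, give each edge $\{x,y\}$ the conductance $\omega(x)\omega(y)$, and join each $x$ to the ground with conductance $\lambda\omega(x)$. Then $\Gamma(z,\cdot)$ is the voltage of the unit current from $z$ to the ground. It is symmetric by reciprocity. A unit current carries at most $1$ through any edge, which gives the second bound.
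\end{proof}

\section{Approximate orbits of the gradient flow}\label{app:flow}

Fix a finite graph with adjacency matrix $A$. On the unit sphere, let $H(y)=\sum_{x,z}A_{xz}y_x^2y_z^2$, and let $\phi$ be the time-one map of the flow $\dot y=\frac18\nabla H(y)$. We use the \L ojasiewicz inequality \cite{Lo} for an analytic function on a compact analytic manifold. It states that the set $\mathcal C$ of critical values is finite, and that for some $\vartheta\in[\frac12,1)$ and $c>0$,
\begin{equation}\label{lojineq}
|\nabla H(y)|\geq c\operatorname{dist}(H(y),\mathcal C)^\vartheta\qquad\text{for all }y.
\end{equation}

\begin{lemma}\label{loj}
There are $\varepsilon_0,c_0>0$, depending only on the graph, with the following property. Fix $c_1>0$ and let $t\to\infty$. Suppose that $y_0,\dots,y_J$ is a sequence with $J\leq t$, that $\max_i|y_{i+1}-\phi(y_i)|$ is negligible, and that the oscillation of $H(y_i)$ is at most $\varepsilon_0$. Then the points $y_i$ with $c_1t\leq i\leq J-c_1t$ lie within $O(t^{-c_0})$ of one another.
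\end{lemma}
\begin{proof}
Along the flow segment from $y_i$ to $\phi(y_i)$, the function $H$ increases by $\frac18\int|\nabla H|^2$. These increases sum to at most $2$. So one of the first $c_1t$ segments has $\int|\nabla H|^2=O(1/t)$. By \eqref{lojineq}, $H$ is within $O(t^{-1/2})$ of a critical value on that segment. The same holds for one of the last $c_1t$ segments.

Take $\varepsilon_0$ smaller than half the least gap in $\mathcal C$. Then the two critical values are the same number $H_*$. Since $H$ is nondecreasing up to negligible errors, $H=H_*+O(t^{-1/2})$ on all segments in between.

Put $\psi(u)=\operatorname{sgn}(u-H_*)|u-H_*|^{1-\vartheta}$. By \eqref{lojineq}, each of these segments has length at most
\[
C\big[\psi(H(\phi(y_i)))-\psi(H(y_i))\big].
\]
Since $\psi$ is H\"older continuous, the sum telescopes up to a negligible error. The total length is $O(t^{-(1-\vartheta)/2})$.
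\end{proof}

\end{document}
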